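\documentclass[12pt,reqno]{amsart}
\usepackage[paper=letterpaper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\bbN}{\mathbb{N}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\bbE}{\mathbb{E}}
\newcommand{\bfx}{\mathbf{x}}
\newcommand{\bfy}{\mathbf{y}}
\newcommand{\bfb}{\mathbf{b}}
\newcommand{\bfe}{\mathbf{e}}
\newcommand{\bfh}{\mathbf{h}}
\newcommand{\bfB}{\mathbf{B}}
\newcommand{\bfX}{\mathbf{X}}
\newcommand{\bfY}{\mathbf{Y}}
\newcommand{\ball}{\mathcal{B}}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calG}{\mathcal{G}}
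\newcommand{\calQ}{\mathcal{Q}}
\newcommand{\calR}{\mathcal{R}}
\newcommand{\calZ}{\mathcal{Z}}
\newcommand{\Xsp}{\mathcal{X}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Infinite Dimensional SDE for the Lennard-Jones Gas]
{Infinite Dimensional Stochastic Differential Equations for the Lennard-Jones Gas out of Equilibrium}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct the out-of-equilibrium dynamics of infinitely many Brownian particles
with Lennard-Jones interaction, in two and three dimensions, at every density and temperature.
The initial condition is any deterministic configuration whose nearest-neighbor distances
decay no faster than a power of $1/\log|x|$.
We prove existence, uniqueness in law, and convergence of the finite systems in total variation.
When the tail of the potential is cut off or decays exponentially,
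the solution is strong and pathwise unique.
The results hold for every repulsive core $|x|^{-s}$ with $s>6$.
\end{abstract}

\maketitle

\section{Introduction}
\label{sect:intro}

The subject of this paper is the infinite system of stochastic differential equations
\begin{align}\label{eq:sde}
 X_i(t)=x_i+\sqrt2\,B_i(t)+\int_0^t\phi_i(\bfX(t'))\,dt',
 \qquad
 \phi_i(\bfx):=-\sum_{j\neq i}\nabla V(x_i-x_j),
\end{align}
where the particles $X_i$, $i\in\bbN$, move in $\bbR^d$, $d\in\{2,3\}$,
and the $B_i$ are independent standard Brownian motions.
The main example is the Lennard-Jones potential at inverse temperature $\beta>0$,
\begin{align}\label{eq:LJ}
 V(x)=\beta\big(|x|^{-12}-|x|^{-6}\big).
\end{align}
We ask whether \eqref{eq:sde} has a unique solution from a \emph{given} configuration, such as $\bbZ^3$.

What has to be excluded is that energy from far away concentrates on a few particles.
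Two difficulties appear in estimating the energy $E\approx R^d$ of a ball of radius $R$.
First, the inflow of energy is controlled by $R^{-2}\sum_ie_i^2$,
where $e_i$ is the energy of the $i$-th particle.
For a singular potential $\sum_ie_i^2$ can be as large as $E^2$,
and then the estimate closes only for $d\leq2$.
Second, It\^o's formula produces the term $\Delta V$, which is more singular than $V$.
The dissipation $\sum_i|\phi_i|^2$ does not dominate this term,
because the forces in a compressed crystal cancel.
This difficulty is present for $d=2$ as well.

In equilibrium, stationarity supplies the missing bounds.
Lang \cite{lang77} constructed the equilibrium process for smooth potentials,
and singular potentials were treated by Dirichlet forms in \cite{osada96,yoshida96,akr98}.
Osada and Tanemura \cite{osada20} obtained strong solutions for \eqref{eq:LJ},
and pathwise uniqueness in a class of solutions close to equilibrium,
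for almost every initial condition with respect to a Gibbs measure.
These results do not decide the question for any specified configuration.
Out of equilibrium, the basic result is due to Fritz \cite{fritz87}.
He solved \eqref{eq:sde} for smooth superstable potentials of finite range when $d\leq4$,
and allowed singular potentials when $d\leq2$ and the noise is absent.
Newtonian dynamics shows a similar division between singular potentials in $d=2$ \cite{fritz77}
and bounded potentials in $d=3$ \cite{cmp00}.
On the line, Tsai \cite{tsai16} proved well-posedness from explicit initial conditions
for the singular interaction of Dyson's model; see also \cite{katori10,assiotis26}.
His proof rests on a monotonicity of the gaps between ordered particles.

Here we prove well-posedness from explicit initial conditions in two and three dimensions.
To our knowledge, this is the first such result for \eqref{eq:sde}
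with a core of Lennard-Jones type in any dimension $d\geq2$.

The main idea is that a concentration of energy is mechanically unstable.
A highly compressed particle is either pushed from all sides, or it sits near a saddle of the energy.
There are few particles of the first kind,
since the forces acting on them must be transmitted to the surroundings.
Particles of the second kind are thrown off the saddle by the noise, and this dissipates energy.
Together these facts improve $E^2$ to a power of $E$ below $5/3$, on average in time,
which is what $d=3$ requires.
The It\^o term is handled by a local, pathwise form of the second law of thermodynamics.

\subsection{Definitions and Statement of the Results}
Throughout, $d\in\{2,3\}$ and $V(x)=v(|x|)$ with $v\in C^\infty((0,\infty))$.
We assume that, for some $s>6$, $r_0\in(0,\frac12)$ and $C<\infty$,
\begin{align}
 \label{eq:core}
 &-v'(r)\geq r^{-s-1}/C,\quad |v^{(k)}(r)|\leq Cr^{-s-k}\ \ (0\leq k\leq3),
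 &&\text{for }r\leq2r_0,\\
 \label{eq:tail}
 &|v'(r)|+|v''(r)|\leq Cr^{-5},
 &&\text{for }r\geq r_0.
\end{align}
This covers $\beta(|x|^{-s}-|x|^{-6})$ for all $\beta>0$ and $s>6$.
We say that $V$ has an \emph{exponential tail} if $r^{-5}$ in \eqref{eq:tail} can be replaced by $e^{-r/C}$,
as is the case for potentials of finite range.

For a configuration $\bfx=(x_i)$ of distinct points and a set $\calQ\subset\bbR^d$, let
\begin{align*}
 r_i=r_i(\bfx):=1\wedge\inf_{j\neq i}|x_i-x_j|,
 \qquad
 W(\bfx;\calQ):=\sum_{x_i\in\calQ}r_i^{-s}.
\end{align*}
We refer to $W$ as the energy.
With $\lg x:=\log(e+|x|)$, our space of initial conditions is
\begin{align*}
 \Xsp:=\Big\{\bfx:\ \inf_i\,r_i(\bfx)\,(\lg x_i)^q>0\ \text{ for some }q<\infty\Big\}.
\end{align*}
It contains every uniformly separated configuration.
By the Borel--Cantelli lemma, it also carries every point process
whose two-point function is $O(\exp(-|x-y|^{-c}))$ near the diagonal.

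A \emph{solution} of \eqref{eq:sde} is a weak solution, on a space with a filtration $(\calF_t)$,
whose paths are continuous and never collide,
and for which only finitely many particles visit a bounded set in a bounded time.
Let $\ball_R(z)$ be the open ball of radius $R$ about $z$, and $\ball_R:=\ball_R(0)$.
A solution is \emph{tempered} if, almost surely, for every $T<\infty$,
\begin{align*}
 \sup_{t\leq T}W(\bfX(t);\ball_R)\leq R^{3+o(1)}\quad\text{as }R\to\infty.
\end{align*}
This holds for every solution of bounded energy density.
It implies that the series in \eqref{eq:sde} converges absolutely, locally uniformly in time.

\begin{theorem}\label{thm:main}
For every $\bfx\in\Xsp$, equation \eqref{eq:sde} has a tempered solution starting from $\bfx$,
and the law of such a solution is unique.
For every $T<\infty$ there is $q<\infty$ such that
\begin{align}\label{eq:reg}
 r_i(\bfX(t))^{-1}+|X_i(t)-x_i|\leq A\,(\lg x_i)^q,
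 \qquad\text{for all }i\text{ and all }t\leq T,
\end{align}
with an almost surely finite $A$. In particular the solution stays in $\Xsp$.
If $V$ has an exponential tail, the solution is strong,
and pathwise uniqueness holds among tempered solutions.
\end{theorem}

Let $\bfX^n$ be the solution of the finite system obtained from \eqref{eq:sde}
by keeping only the particles with $|x_i|\leq n$ (see Lemma~\ref{lem:finite}).

\begin{theorem}\label{thm:conv}
Let $\bfX$ be the solution given by Theorem~\ref{thm:main}, and fix $T<\infty$.
\begin{enumerate}[label=(\alph*)]
\item The total variation distance between the laws of
$(X_i)_{|x_i|\leq n/4}$ and $(X^n_i)_{|x_i|\leq n/4}$ on $[0,T]$ tends to zero as $n\to\infty$.
\item If $V$ has an exponential tail and all the systems are driven by the same Brownian motions,
then $\sup_{t\leq T}|X^n_i(t)-X_i(t)|\to0$ almost surely, for every $i$.
\end{enumerate}
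\end{theorem}

\begin{remark}
For the untruncated potential \eqref{eq:LJ} we obtain uniqueness in law but not pathwise uniqueness.
The proof does not extend to $d\geq4$.
It uses the noise in an essential way, and so it does not cover the deterministic gradient flow.
\end{remark}

Section~\ref{sect:outline} reduces both theorems to an energy estimate and a comparison estimate.
Section~\ref{sect:static} collects deterministic inequalities.
The energy estimate is proved in Sections~\ref{sect:instab}--\ref{sect:energy},
and the comparison estimate in Section~\ref{sect:compare}.

\section{Proof of Theorems~\ref{thm:main} and~\ref{thm:conv}}
\label{sect:outline}

Fix $T<\infty$. The letters $C$ and $c$ denote positive constants that depend on $V$, $d$ and $T$.
In Propositions~\ref{prop:reg}--\ref{prop:compare} they may also depend on $\bfx\in\Xsp$.
They never depend on the solution under consideration, which may have finitely or infinitely many particles.

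A small $\eps=\eps(s)>0$ will be fixed in Section~\ref{sect:instab}. Define the event
\begin{align*}
 \calG_R(z):=\Big\{W(\bfX(t);\ball_{2^kR}(z))\leq(2^kR)^{3+\eps}
 \ \text{ for all }t\leq T\text{ and }k=0,1,\ldots\Big\}.
\end{align*}
Our main estimate says that this bound passes from large balls to small ones.

\begin{proposition}[energy estimate]\label{prop:energy}
There is $R_0<\infty$ such that, for all $R\geq R_0$ and $z\in\bbR^d$,
every tempered solution with $W(\bfX(0);\ball_{2R}(z))\leq R^{3+\eps/2}$ satisfies
\begin{align*}
 \bbP\big(\calG_{2R}(z)\setminus\calG_R(z)\big)\leq\exp(-R^{\eps/2}).
\end{align*}
\end{proposition}

\begin{proposition}[regularity]\label{prop:reg}
Let $\bfx\in\Xsp$. There is $q<\infty$ with the following property.
For every tempered solution starting from $\bfx$, and for every $\bfX^n$,
the event $\calR_A$ that \eqref{eq:reg} holds with a given constant $A$
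has probability at least $1-C\exp(-A^c)$.
\end{proposition}

\begin{proof}
Both $\bfx$ and its subconfigurations have energy at most $CR^3\log^C(e+|z|+R)$ in $\ball_{2R}(z)$.
If $a$ and $q_1$ are large, Proposition~\ref{prop:energy} therefore applies
to all $R\geq R_z:=a(\lg z)^{q_1}$.
By temperedness, $\calG_{2^kR_z}(z)$ occurs for some $k$ almost surely. Hence
\begin{align*}
 \sum_{z\in\bbZ^d}\bbP\big(\calG_{R_z}(z)^c\big)
 \leq\sum_{z\in\bbZ^d}\sum_{k\geq0}\exp\big(-(2^kR_z)^{\eps/2}\big)\leq C\exp(-a^c).
\end{align*}
When all the events $\calG_{R_z}(z)$ occur, we have $r_i(\bfX(t))^{-1}\leq Ca(\lg X_i(t))^{q_1}$ for all $i$,
and thus $|\phi_i(\bfX(t))|\leq(a\lg X_i(t))^C$.
Outside an event of probability $Ce^{-a}$, we also have $\sup_{t\leq T}|B_i(t)|\leq a\lg x_i$ for all $i$.
The displacement $y_i:=\sup_{t\leq T}|X_i(t)-x_i|$ then satisfies $y_i\leq(a\log(e+|x_i|+y_i))^C$,
so it is bounded by a power of $a\lg x_i$.
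This gives \eqref{eq:reg} with $A$ a power of $a$.
\end{proof}

\begin{proposition}[comparison]\label{prop:compare}
Let $\bfx\in\Xsp$ and $n\geq C$.
Let $\bfX$ be a tempered solution starting from $\bfx$, or $\bfX=\bfX^{n'}$ with $n'\geq n$.
\begin{enumerate}[label=(\alph*)]
\item The laws of $(X_i)_{|x_i|\leq n/4}$ and $(X^n_i)_{|x_i|\leq n/4}$ on $[0,T]$
are within $n^{-1/20}$ in total variation.
\item If $V$ has an exponential tail and $\bfX$, $\bfX^n$ have the same noise,
then with probability at least $1-n^{-2}$ we have
$\sup_{t\leq T}|X_i(t)-X^n_i(t)|\leq e^{-\sqrt n}$ whenever $|x_i|\leq n/2$.
\end{enumerate}
\end{proposition}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:conv}]
By Proposition~\ref{prop:compare}(a) with $\bfX=\bfX^{n'}$,
any finite set of coordinates of $\bfX^n$ converges in law.
Let $(\bfX,\bfB)$ be a limit point in law of $(\bfX^n,\bfB)$.
The conditions \eqref{eq:reg} are closed, so the bound of Proposition~\ref{prop:reg} holds for $\bfX$.
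On $\calR_A$, the contribution to $\phi_i$ of the particles with $|x_j|>\rho$
tends to zero as $\rho\to\infty$, uniformly in $n$ and $t\leq T$.
The remaining finite sum is a bounded continuous function of the positions.
Thus \eqref{eq:sde} passes to the limit,
and so does the independence of the increments of $\bfB$ from the past of $(\bfX,\bfB)$.
By \eqref{eq:reg}, $\bfX$ is a tempered solution.

Applied to an arbitrary tempered solution, Proposition~\ref{prop:compare}(a)
gives Theorem~\ref{thm:conv}(a), and hence uniqueness in law.
For an exponential tail, Proposition~\ref{prop:compare}(b) and the Borel--Cantelli lemma show that
every tempered solution is the almost sure limit of the processes $\bfX^n$ built from its own noise.
This gives Theorem~\ref{thm:conv}(b), adaptedness to the noise, and pathwise uniqueness.
\end{proof}

\subsection{Outline of the Proof of Proposition~\ref{prop:energy}}
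Let $E=R^{3+\eps}$. The first goal is to bound the time integral of $\sum_ir_i^{-2s}$ by $o(R^2E)$.
We call a particle \emph{braced} if the forces from its neighbors have a sizable component in every direction,
and \emph{loose} otherwise.
Braced particles are controlled in Lemma~\ref{lem:balance},
by testing the forces against a monotone map.
This is a particle version of Serre's compensated integrability \cite{serre18,serre21}.
A loose particle gives the Hessian of the energy a large negative eigenvalue.
Lemma~\ref{lem:trap} shows that the system is then likely to leave its position quickly.
Its proof compares two trajectories, as in the saddle-point analysis of \cite{jin17},
and uses the Dirichlet quotient of Agmon and Nirenberg \cite{agmon67}.

The second goal is to show that the noise cannot pump energy into a ball.
This is Lemma~\ref{lem:second}, a localized version of the integral fluctuation theorem \cite{seifert05};
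see \cite{horowitz14} for second laws for subsystems.
Its error terms are of the size of the It\^o term, but they are confined to a shell of bounded width.
Averaging over the radius of the shell gains a factor $R^{-1}$.

\section{Packing and Force Balance}
\label{sect:static}

After decreasing $r_0$, we may assume $v(r)\geq cr^{-s}$ on $(0,2r_0]$.
Let $U(x)=u(|x|)$ be the product of $V$ with a smooth nonincreasing cutoff
that equals $1$ on $[0,r_0]$ and vanishes beyond $2r_0$.
Then $u$ is nonnegative, nonincreasing and of range less than $1$.
The remaining force $K:=\nabla U-\nabla V$ is smooth, with $|K|+|\nabla K|\leq C(1+|x|)^{-5}$.
Write $x_{ij}:=x_i-x_j$, $n_{ij}:=x_{ij}/|x_{ij}|$ and $f_{ij}:=-u'(|x_{ij}|)\geq0$. Then
\begin{align*}
 \phi_i=F_i+K_i,\qquad F_i:=\sum_{j\neq i}f_{ij}n_{ij},\qquad K_i:=\sum_{j\neq i}K(x_{ij}).
\end{align*}
We also set
\begin{align*}
 S_p(\calQ):=\sum_{x_i\in\calQ}r_i^{-p},\qquad
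 \Phi(\calQ):=\sum_{x_i\in\calQ}|F_i|^2,
\end{align*}
so that $W=S_s$, and $N:=S_0$ counts particles.

\begin{lemma}\label{lem:pack}
Let $\calQ^+$ be the $1$-neighborhood of $\calQ$. For $p\geq s$ and $k\in\{1,2\}$,
\begin{align}\label{eq:pairs}
 \sum_{x_i\in\calQ}\Big(\sum_{j:\,0<|x_{ij}|<1}|x_{ij}|^{-p}\Big)^k\leq CS_{kp}(\calQ^+).
\end{align}
If $\calQ$ lies in a ball of radius $\ell\geq1$, then
\begin{align}\label{eq:count}
 N(\calQ)\leq C\big(\ell^sW(\calQ)\big)^{3/(s+3)}.
\end{align}
\end{lemma}

\begin{proof}
In an $r$-separated set, $\sum_{j\neq i}|x_{ij}|^{-p'}\leq Cr^{-p'}$ for every $p'>d$.
The particles $j$ with $r_j\geq r_i$ are $r_i$-separated.
Assigning each pair to the member with the smaller value of $r$ therefore gives \eqref{eq:pairs} for $k=1$.

The balls $\ball_{r_j/2}(x_j)$ are disjoint, so $\sum_{j\neq i}r_ir_j^d|x_{ij}|^{-d-1}\leq C$.
By the Cauchy--Schwarz inequality, the square in \eqref{eq:pairs} is thus at most
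$C\sum_j(r_i\wedge r_j)^{-d-1}|x_{ij}|^{d+1-2p}$, and the same assignment settles $k=2$.
Finally, $\sum_{x_i\in\calQ}r_i^d\leq C\ell^d$,
so H\"older's inequality gives $N\leq C(\ell^sW)^{d/(s+d)}$. This implies \eqref{eq:count}.
\end{proof}

Given a constant $c_1>0$, we call particle $i$ \emph{braced} if
\begin{align}\label{eq:braced}
 \sum_{j\neq i}f_{ij}|\theta\cdot n_{ij}|\geq c_1r_i^{-s-1}
 \quad\text{for every unit vector }\theta,
\end{align}
and \emph{loose} otherwise. The next lemma fixes $c_1$.

\begin{lemma}\label{lem:loose}
There are $c_1,c_2>0$ such that every loose particle $i$ with $r_i\leq r_0$ admits a unit vector $\theta$ with
\begin{align*}
 \sum_{j\neq i}\theta\cdot\nabla^2U(x_{ij})\theta\leq-3c_2r_i^{-s-2}+CN(\ball_1(x_i)).
\end{align*}
\end{lemma}

\begin{proof}
Take $\theta$ violating \eqref{eq:braced}. We have
\begin{align*}
 \theta\cdot\nabla^2U(x_{ij})\theta
 =-\frac{f_{ij}}{|x_{ij}|}+\Big(u''(|x_{ij}|)+\frac{f_{ij}}{|x_{ij}|}\Big)(\theta\cdot n_{ij})^2.
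\end{align*}
By \eqref{eq:core}, the first terms sum to at most $-cr_i^{-s-2}$.
The second term is at most $Cr_i^{-1}f_{ij}|\theta\cdot n_{ij}|$ if $|x_{ij}|\leq r_0$, and at most $C$ otherwise.
It remains to take $c_1$ small.
\end{proof}

\begin{lemma}\label{lem:balance}
Let $\calQ$ be a ball of radius $\ell\geq1$.
Let $I$ be a set of braced particles in $\calQ$, or a single particle in $\calQ$ with $r_i\leq r_0$. Then
\begin{align*}
 \sum_{i\in I}r_i^{-2s-2}\leq C\Big(N(2\calQ)\,\Phi(2\calQ)+\ell^{-2}W(3\calQ)^2\Big).
\end{align*}
\end{lemma}

\begin{proof}
Let $m_i$, $i\in I$, be proportional to $r_i^{-2s-2}$, with sum $1$.
By the Minkowski-type theorem of \cite{aha98}, there are constants $a_i$ such that the convex cells
\begin{align*}
 \mathcal{C}_i:=\{y:\ |y|\leq1,\ x_i\cdot y-a_i=\Psi(y)\},
 \qquad\Psi(y):=\max_{i\in I}(x_i\cdot y-a_i),
\end{align*}
have volumes $m_i|\ball_1|$.
For every particle $j$, choose a maximizer $\xi_j$ of $x_j\cdot y-\Psi(y)$ over $|y|\leq1$.
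For $i\in I$ the set of maximizers is $\mathcal{C}_i$, and we take $\xi_i$ to be its centroid.
Any maximizers $y$ for $x_i$ and $y'$ for $x_j$ satisfy $(y-y')\cdot n_{ij}\geq0$.
In particular $(\xi_i-\xi_j)\cdot n_{ij}\geq0$ for all pairs.

The distance from the centroid of a convex body to a supporting hyperplane
is at least $1/(d+1)$ times the width in that direction.
The cell $\mathcal{C}_i$ contains a segment of length $m_i^{1/d}\geq m_i^{1/2}$, in some direction $\theta_i$.
Hence, for $i\in I$,
\begin{align*}
 (\xi_i-\xi_j)\cdot n_{ij}\geq\max_{y\in\mathcal{C}_i}\,(\xi_i-y)\cdot n_{ij}
 \geq c\,m_i^{1/2}|\theta_i\cdot n_{ij}|.
\end{align*}
By \eqref{eq:braced}, it follows that
\begin{align}\label{eq:gain}
 \sum_{i\in I}\sum_{j\neq i}f_{ij}(\xi_i-\xi_j)\cdot n_{ij}
 \geq c\sum_{i\in I}m_i^{1/2}r_i^{-s-1}=c\Big(\sum_{i\in I}r_i^{-2s-2}\Big)^{1/2}.
\end{align}
If $I=\{i\}$, the cell is the whole ball and $\theta_i$ may point to the nearest neighbor.
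So \eqref{eq:gain} holds in this case without \eqref{eq:braced}.

Let $\zeta$ be a cutoff equal to $1$ on $\calQ$ and supported in $2\calQ$, with $|\nabla\zeta|\leq C/\ell$,
and let $\zeta_i:=\zeta(x_i)$. Then
\begin{align*}
 2\sum_i\zeta_i\,\xi_i\cdot F_i
 =\sum_{i\neq j}\zeta_if_{ij}(\xi_i-\xi_j)\cdot n_{ij}
 +\sum_{i\neq j}(\zeta_i-\zeta_j)f_{ij}\,\xi_j\cdot n_{ij}.
\end{align*}
The left side is at most $2(N(2\calQ)\Phi(2\calQ))^{1/2}$.
The first sum on the right has nonnegative terms and contains those of \eqref{eq:gain}.
By \eqref{eq:pairs}, the second is at most $CW(3\calQ)/\ell$ in absolute value.
\end{proof}

\begin{lemma}\label{lem:finite}
With finitely many particles, starting from distinct points,
\eqref{eq:sde} has a unique global strong solution, and there are no collisions.
\end{lemma}

\begin{proof}
The drift is locally Lipschitz, and it is bounded while $H:=\sum_{i<j}U(x_{ij})$ is bounded.
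Let $r:=\min_ir_i$, and allow constants to depend on the number of particles.
Lemma~\ref{lem:balance} with $\ell\to\infty$ gives $r^{-2s-2}\leq C(1+\Phi(\bbR^d))$.
The generator applied to $H$ is at most $-\frac12\Phi(\bbR^d)+Cr^{-s-2}$, which is therefore bounded above.
So $H$ does not blow up.
\end{proof}

\section{Instability of Concentrated Energy}
\label{sect:instab}

\subsection{Setup}
In Sections~\ref{sect:instab}--\ref{sect:energy} we work under the assumptions of Proposition~\ref{prop:energy},
with $z=0$ and $R$ large. Let
\begin{align*}
 g:=\frac{12s^2+22s+12}{3s(5s+6)}\in(\tfrac45,1).
\end{align*}
We shall use the two inequalities
\begin{align}\label{eq:exponents}
 2g<\frac53+\frac4{3s},
 \qquad
 \frac{s+3}{s+1}\,g+\frac12+\frac2{3s}<\frac{4(s+2)}{3s}.
\end{align}
After clearing denominators, they read $s^2+6s>0$ and $s^3-s^2+6s>0$.
Choose $\kappa>0$ small depending on $s$, and then $\eps>0$ small depending on $s$ and $\kappa$. Set
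\begin{align*}
 E:=R^{3+\eps},\qquad e_0:=E^{2/3-\kappa},\qquad D:=E^{1+4/(3s)}.
\end{align*}
With these choices,
\begin{align}\label{eq:small}
 e_0\leq R^{2-2\eps},\qquad Ee_0^{2/s}\leq DR^{-2\eps},\qquad
 D\leq ER^{3/4},\qquad E^{2g}e_0^{-2/s}\leq Ee_0.
\end{align}
We write $S_p(\rho)$ and $\Phi(\rho)$ for $S_p(\ball_\rho)$ and $\Phi(\ball_\rho)$ evaluated at $\bfX(t)$,
and $\calD(\rho):=\int_0^T\Phi(\rho)\,dt$.
The radii $\rho$ and $\rho'$ will always be deterministic, in $[R,2R]$, with $\rho'-\rho\geq\eps R/100$.

A statement holds \emph{with high probability} if it holds on $\calG_{2R}(0)$
except for an event of probability at most $R^Ce^{-cR^\eps}$.
For example, for any given predictable $\Theta$, with high probability
\begin{align}\label{eq:mart}
 \Big|\int_0^t\Theta\cdot d\bfB\Big|\leq\frac12\int_0^t|\Theta|^2\,dt'+R^\eps\quad\text{for all }t\leq T.
\end{align}

We record some crude bounds on $\calG_{2R}(0)$. For all $t\leq T$, and some $\eps_1\in(0,\eps)$,
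\begin{align}\label{eq:crude}
 \min_{|X_i|<4R}r_i\geq cE^{-1/s},\qquad
 \sum_{|X_i|<4R}(1+|K_i|^2)\leq CER^{-\eps_1},\qquad
 \sum_{|X_i|<4R}|\phi_i|^2\leq R^8.
\end{align}
The first is immediate. For the second, let $N_y$ count the particles of $\ball_{8R}$ in the unit cube at $y\in\bbZ^d$.
By \eqref{eq:count}, $\sum_yN_y^m\leq CE$ with $m=(s+3)/3>3$. In particular $N_y\leq CE^{1/3}$.
The particles outside $\ball_{8R}$ contribute at most $CER^{-5}$ to $K_i$.
By the Young and H\"older inequalities, the sum in question is at most
$C\sum_yN_y^3\leq CR^{3(1-3/m)}E^{3/m}$, so $\eps_1=\eps(1-3/m)$ works.
The third bound follows from the second and \eqref{eq:pairs}, since $E^{2+2/s}=o(R^8)$.

Let $t_k:=k\tau$ be a grid that divides $[0,T]$ evenly, with $\tau\in[R^{-8}/2,R^{-8}]$.
Number the particles in the order in which they first meet the closure of $\ball_{3R}$,
breaking ties by their labels.
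By the strong Markov property of $\bfB$, with high probability the first $\lceil R^{12}\rceil$ of them satisfy
\begin{align}\label{eq:modulus}
 |B_i(t)-B_i(t')|\leq R^\eps(|t-t'|\vee\tau)^{1/2}
\end{align}
for all $t,t'$ between their arrival and $T$.
By \eqref{eq:crude}, such a particle moves by at most $R^{-3}$ in time $\tau$ from any position with $|X_i|\leq3R$.
It is therefore in $\ball_{4R}$ at some grid time, and at most $CE/\tau<R^{12}$ particles have this property.
So fewer than $R^{12}$ particles visit $\ball_{3R}$, and they all satisfy \eqref{eq:modulus}.
We denote this subevent of $\calG_{2R}(0)$ by $\calG$.

\subsection{The Sum of the Squared Energies}
The rest of this section proves the following bound.

\begin{proposition}\label{prop:square}
With high probability,
\begin{align*}
 \int_0^TS_{2s}(\rho)\,dt\leq CEe_0\Big(1+\frac{\calD(\rho')}{D}\Big)\log R.
\end{align*}
\end{proposition}

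Particles with $r_i^{-s}<e_0$ contribute at most $CEe_0$ to $S_{2s}(\rho)$.
For the others, let $\rho'':=(\rho+\rho')/2$ and $\ell:=E^{1-g}=o(R)$.
The number $g$ was chosen so that $(\ell^sE)^{3/(s+3)}D=E^{2g}=E^2/\ell^2$.
Cover $\ball_{\rho''+1}$ by balls of radius $\ell$ whose triples have bounded overlap.
Lemma~\ref{lem:balance} and \eqref{eq:count} give, on $\calG$ and at all times,
\begin{align}\label{eq:static}
 \max_{|X_i|<\rho''+1}r_i^{-2s-2}+\sum_{|X_i|<\rho,\ i\text{ braced}}r_i^{-2s-2}
 \leq CE^{2g}\Big(1+\frac{\Phi(\rho')}{D}\Big).
\end{align}
By the last inequality of \eqref{eq:small}, the braced particles with $r_i^{-s}\geq e_0$
thus contribute at most $CEe_0(1+\Phi(\rho')/D)$.

We sort the remaining loose particles into $O(\log R)$ levels $r_i\in(r/2,r]$,
where $r=2^{-j}e_0^{-1/s}$, $j\geq0$, and $r^{-s}\leq CE$. Fix a level $r$ and put
\begin{align*}
 k:=r^{-s-2},\qquad\Phi_r:=Dr^{-s}/e_0,\qquad\ell_1:=R^{1-\eps}.
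\end{align*}
Divide $[0,T]$ into equal \emph{windows} of length $\tau_r\in[R^\eps/k,2R^\eps/k]$.
Define $\delta$ and $r_*$ by
\begin{align*}
 \delta:=3\tau_r\Phi_r^{1/2},\qquad r_*^{-s-1}:=C_*E^g(\Phi_r/D)^{1/2},
\end{align*}
where $C_*$ is a large constant. We claim that
\begin{align}\label{eq:scales}
 \Phi_r\geq kE^{1/5},\qquad
 \delta\leq R^{-\eps}E^{-1/s},\qquad
 \delta r_*^{-s-3}+\frac{E^{1+1/s}}{\ell_1}+E^{1/3}\leq kR^{-2\eps}.
\end{align}
The first holds because $\Phi_r/k=Dr^2/e_0\geq cE^{1/3-2/(3s)}$.
For the other two, the worst case is $r^{-s}=e_0$.
There, up to factors $E^{O(\kappa+\eps)}$, we have
$k=E^{2(s+2)/(3s)}$, $\delta E^{1/s}=E^{-1/6+1/(3s)}$ and $E^{1+1/s}/(\ell_1k)=E^{-1/(3s)}$.
Moreover $\delta r_*^{-s-3}/k$ is a negative power of $E$ by the second inequality of \eqref{eq:exponents}.

A window is \emph{calm} if the integral of $\Phi(\rho')$ over it is at most $\tau_r\Phi_r$.
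For a given window, let $\bfx$ now denote the configuration at its start, and set
\begin{align*}
 J:=\{i:|x_i|<\rho''\},\qquad
 H(\bfy):=\sum_{i<j,\ i,j\in J}U(y_i-y_j),\qquad
 \mathsf{A}:=\nabla^2H(\bfx_J).
\end{align*}
The window is \emph{primed} if the following hold:
\begin{itemize}
\item $W(\bfx;\ball_{2R})\leq(2R)^{3+\eps}$, and $r_i(\bfx)\geq r_*$ for all $i\in J$;
\item $\bfe\cdot\mathsf{A}\bfe\leq-c_2k$ for some unit vector $\bfe\in(\bbR^d)^J$
supported on a single particle $i_0$ with $|x_{i_0}|\leq\rho+1$.
\end{itemize}
Whether a window is primed is known at its start.
For a primed window, take the least admissible $i_0$,
let $w$ be the diagonal matrix with entries $w_i:=\exp(-|x_i-x_{i_0}|/\ell_1)$, and let
\begin{align*}
 \phi^J_i(\bfy):=-\nabla_iH(\bfy)+\sum_{j\in J:\ 0<|x_{ij}|\leq\ell_1}K(y_i-y_j),\qquad i\in J.
\end{align*}
Let $\calZ$ be the set of continuous paths $\bfb:[0,\tau_r]\to(\bbR^d)^J$, $\bfb(0)=0$,
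for which there is a path $\bfy$ with $\bfy(0)=\bfx_J$ such that $\bfy-\sqrt2\,\bfb$ is absolutely continuous and
\begin{align}\label{eq:trap}
 \max_{i\in J}|y_i-x_i|\leq\delta,
 \qquad
 \Big|w\Big(\frac{d}{dt}(\bfy-\sqrt2\,\bfb)-\phi^J(\bfy)\Big)\Big|\leq1
 \qquad\text{a.e.\ on }[0,\tau_r].
\end{align}
Here $|\cdot|$ is the Euclidean norm.
Thus $\calZ$ consists of the noise paths under which a small outside force could keep the particles in place.
It is closed, by the Arzel\`a--Ascoli theorem.

\begin{lemma}\label{lem:calm}
On $\calG$, every calm window has the following properties.
\begin{enumerate}[label=(\alph*)]
\item If $\ball_\rho$ contains a loose particle of level $r$ at some time in the window, then the window is primed.
\item If the window is primed, then the increment path of $(B_i)_{i\in J}$ over the window lies in $\calZ$.
\end{enumerate}
\end{lemma}

\begin{proof}
During any part of the window that it spends in $\ball_{\rho'}$, a particle moves by at most
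$\tau_r\Phi_r^{1/2}+C\tau_rE^{1/2}+\sqrt2R^\eps\tau_r^{1/2}\leq\delta$,
by \eqref{eq:crude}, \eqref{eq:modulus} and \eqref{eq:scales}.
So every particle that meets $\ball_{\rho'-1}$ moves by at most $\delta$ during the whole window.
As $\delta=o(E^{-1/s})$, the distances between such particles change by factors $1+o(1)$.

(a) At some time in the window $\Phi(\rho')\leq\Phi_r$.
Applying \eqref{eq:static} at that time, we get $r_i\geq r_*$ for $i\in J$ throughout the window, if $C_*$ is large.
Lemma~\ref{lem:loose} provides $\bfe$ with $\bfe\cdot\nabla^2H\,\bfe\leq-3c_2k+CE^{1/3}$ at some time in the window.
This quantity varies by at most $C\delta r_*^{-s-3}$ over the window. Now use \eqref{eq:scales}.

(b) Take $\bfy=\bfX_J$. If $|x_i|\leq\rho''-2\ell_1$,
the particles omitted from $\phi^J_i$ stay at distance at least $\ell_1/2$ from $X_i$,
so $|\phi_i-\phi^J_i|\leq CE\ell_1^{-5}$.
For the other $i\in J$ we have $w_i\leq e^{-cR^\eps}$ and $|\phi_i-\phi^J_i|\leq R^C$.
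Since $|J|\leq CE$ and $E^{3/2}\ell_1^{-5}\to0$, we obtain \eqref{eq:trap}.
\end{proof}

\begin{lemma}\label{lem:trap}
For a primed window, $\calZ$ has Wiener measure at most $1/4$.
\end{lemma}

\begin{proof}
Let $\eta:=kR^{-\eps}$. We use the Schur test, that is, we bound row and column sums of matrices.
Together with \eqref{eq:scales} it gives $\|\mathsf{A}\|\leq Cr_*^{-s-2}\leq k/\delta$ and,
whenever $\max_i|y_i-x_i|\leq\delta$,
\begin{align}\label{eq:frozen}
 \big\|w\,\nabla\phi^J(\bfy)\,w^{-1}+\mathsf{A}\big\|
 \leq C\Big(\delta r_*^{-s-3}+\frac{E^{1+1/s}}{\ell_1}+E^{1/3}\Big)\leq\eta.
\end{align}
The first term accounts for $\nabla^2H(\bfy)-\mathsf{A}$.
The second accounts for $w\mathsf{A}w^{-1}-\mathsf{A}$,
using $|w_i/w_j-1|\leq C|x_{ij}|/\ell_1$ and $r_i\geq cE^{-1/s}$.
The third accounts for $K$, using that a unit cube holds at most $CE^{1/3}$ particles of $J$.

Let $\tau_0:=c_3\delta^2/k$ for a small constant $c_3$, and $\bfh(t):=(1\wedge t/\tau_0)\,\bfe$.
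We claim that $\bfb$ and $\bfb+a\bfh$ cannot both lie in $\calZ$ if $a\geq\sqrt{\tau_0}/4$.
Suppose that they do, with paths $\bfy$ and $\bfy'$, and let $Z:=w(\bfy'-\bfy)$.
Then $Z$ is absolutely continuous, $Z(0)=0$, and by \eqref{eq:trap}--\eqref{eq:frozen},
\begin{align*}
 \dot Z=-\mathsf{A}Z+\sqrt2\,a\dot\bfh+\zeta,\qquad|\zeta|\leq\eta|Z|+2.
\end{align*}
Note that $\eta a\geq c(\Phi_r/k)^{1/2}\to\infty$ as $R\to\infty$.
Gronwall's inequality on $[0,\tau_0]$ therefore gives $|Z(\tau_0)-\sqrt2a\bfe|\leq Cc_3\delta a$.
Put $\hat Z:=Z/|Z|$ and $\lambda:=-\hat Z\cdot\mathsf{A}\hat Z$. For $c_3$ small,
\begin{align*}
 |Z(\tau_0)|\geq a,\qquad\lambda(\tau_0)\geq c_2k-Cc_3\delta\|\mathsf{A}\|\geq c_2k/2.
\end{align*}
After time $\tau_0$, and as long as $|Z|\geq a/2$, we have $|\zeta|\leq2\eta|Z|$. Hence
\begin{align*}
 \dot\lambda=2|(\mathsf{A}+\lambda)\hat Z|^2-2(\mathsf{A}+\lambda)\hat Z\cdot\frac{\zeta}{|Z|}\geq-2\eta^2,
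 \qquad
 \frac{d}{dt}\log|Z|\geq\lambda-2\eta.
\end{align*}
Since $\eta^2\tau_r\leq2kR^{-\eps}$, the norm $|Z|$ grows at rate at least $c_2k/4$ up to time $\tau_r$.
So $|Z(\tau_r)|\geq R^{-C}e^{cR^\eps}$. This contradicts $|Z|\leq2\delta|J|^{1/2}$, and proves the claim.

A Brownian path $\bfb$ is the sum of $\xi\bfh$, where $\xi:=\bfe\cdot\bfb(\tau_0)$, and a path independent of $\xi$.
Given that path, the claim confines $\xi$ to an interval of length $\sqrt{\tau_0}/4$ on the event $\bfb\in\calZ$.
As $\xi$ is Gaussian with variance $\tau_0$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:square}]
Let $n_+$ be the number of primed windows whose noise lies in $\calZ$,
and $n_-$ the number of other primed windows.
By Lemma~\ref{lem:trap} and successive conditioning, $\bbE\,2^{n_+-n_-}\leq1$.
So $n_+\leq n_-+R^\eps$ with high probability.
The windows that are not calm have total length at most $\calD(\rho')/\Phi_r$,
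and by Lemma~\ref{lem:calm}(b) they include those counted by $n_-$.
By Lemma~\ref{lem:calm}(a), the times at which $\ball_\rho$ contains a loose particle of level $r$
therefore have measure at most $2\calD(\rho')/\Phi_r+R^\eps\tau_r$.
At such times the particles of level $r$ contribute at most $Cr^{-s}E$ to $S_{2s}(\rho)$.
The loose particles of level $r$ thus contribute at most $CEe_0\calD(\rho')/D+CER^{2\eps}$ to the time integral.
Summing over the levels completes the proof.
\end{proof}

\section{A Local Second Law}
\label{sect:second}

Fix a radius $a\in[R,2R]$.
Let $G=(G_i)$ assign a vector to each particle of a configuration,
smoothly away from collisions and without regard to the labels.
Suppose that $G_i=0$ when $|x_i|\geq a+1$,
and that the particles outside $\ball_{a+2}$ have no effect on the vectors assigned to the others.
Write
\begin{align*}
 \int G\circ d\bfX:=\int\sum_iG_i\cdot dX_i+\int\dv G\,dt,\qquad\dv G:=\sum_i\nabla_i\cdot G_i,
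\end{align*}
for the Stratonovich integral.
When $G$ is the force, this is the heat given off by the particles.
The next lemma says that it cannot be very negative.

\begin{lemma}\label{lem:second}
With high probability, for every grid time $t_m\geq t_1$,
\begin{align*}
 -\int_{t_1}^{t_m}G\circ d\bfX
 \leq{}&C\int_0^T\sum_{|X_i|\leq a}|G_i-\phi_i|^2\,dt+CER^{-\eps_1}\log R\\
 &+C\log R\int_0^T\sum_{a<|X_i|<a+7}\big(R^{3\eps}+|\phi_i|^2+|G_i|^2\big)\,dt.
\end{align*}
\end{lemma}

\begin{proof}
It suffices to treat one value of $m$. Call $[t_k,t_{k+1}]$ the $k$-th step, and set $G:=0$ during step $0$.
During step $k$, let $\tilde\phi_i:=\phi_i$ if $|X_i(t_k)|<a+6$, and $\tilde\phi_i:=0$ otherwise.
With all integrals taken over step $k$, define
\begin{align*}
 M_k&:=\exp\Big(-\frac1{\sqrt2}\int\tilde\phi\cdot d\bfB-\frac14\int|\tilde\phi|^2dt\Big),\\
 M'_k&:=\exp\Big(-\frac12\int G\cdot d\bfX-\frac14\int|G|^2dt-\int\dv G\,dt\Big).
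\end{align*}
On $\calG$ we have $\tilde\phi_i=\phi_i$ whenever $G_i\neq0$. Therefore
\begin{align}\label{eq:logM}
 \log\prod_{k<m}M_kM'_k
 =-\int_{t_1}^{t_m}G\circ d\bfX
 +\frac1{\sqrt2}\int_0^{t_m}(G-\tilde\phi)\cdot d\bfB
 -\frac14\int_0^{t_m}|G-\tilde\phi|^2dt.
\end{align}

We use two facts about these weights.
First, $M_k$ removes the drift of the particles that are in $\ball_{a+6}$ at time $t_k$.
Precisely, let $\Psi\geq0$ be a functional of their paths over step $k$.
By Girsanov's theorem, localization and Fatou's lemma,
$\bbE(M_k\Psi\,|\,\calF_{t_k})$ is at most the mean of $\Psi$ for independent driftless particles with the same starting points.
Second, consider finitely many driftless particles and a smooth compactly supported $G$.
By the Girsanov and Feynman--Kac formulas, the map
\begin{align}\label{eq:FP}
 h\longmapsto\bbE\big(M'_k\,h(\bfX(t_{k+1}))\,\big|\,\bfX(t_k)=\cdot\,\big)
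\end{align}
is the semigroup of $h\mapsto\Delta h-\dv(Gh)$ at time $\tau$.
It thus preserves the Lebesgue integral of $h$.

The set of relevant particles changes in time, and we deal with this by a union bound.
Identify the particles by their order of arrival, as in Section~\ref{sect:instab}.
A \emph{schedule} is a deterministic sequence $I_0,\ldots,I_m$ of subsets of $\{1,\ldots,\lceil R^{12}\rceil\}$
with $I_0=I_m=\emptyset$. Its \emph{size} is
\begin{align*}
 n:=\sum_k|I_{k+1}\setminus I_k|=\sum_k|I_k\setminus I_{k+1}|.
\end{align*}
There are at most $R^{Cn}$ schedules of size $n$.
For a given schedule, let $\Omega_k$ be the event that
\begin{enumerate}[label=(\roman*)]
\item all the particles of $I_k\cup I_{k+1}$ are in $\ball_{a+6}$ at times $t_k$ and $t_{k+1}$;
\item if $k\geq1$, then during step $k$ the particles of $I_k$ stay in $\ball_{3R}$
at mutual distances at least $1/R$, and no other particle meets $\ball_{a+2}$.
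\end{enumerate}
By backward induction on $k$, we construct functions $h_k\geq0$ on $(\bbR^d)^{I_k}$ such that,
when the particles of $I_k$ have arrived by time $t_k$,
\begin{align*}
 \bbE\Big(\prod_{j=k}^{m-1}M_jM'_j\mathbf{1}_{\Omega_j}\,\Big|\,\calF_{t_k}\Big)\leq h_k\big(\bfX_{I_k}(t_k)\big).
\end{align*}
Start with $h_m=1$. On $\Omega_k$, the weight $M'_k$ can be computed from the particles of $I_k$ alone,
with a smooth compactly supported modification of $G$.
By (i) and the first fact, the particles of $I_k\cup I_{k+1}$ may be treated as independent and driftless.
The positions at time $t_{k+1}$ of those in $I_{k+1}\setminus I_k$ then have densities at most $\tau^{-d/2}$.
So we obtain $h_k$ from $h_{k+1}$ in three operations.
We integrate out each variable in $I_{k+1}\setminus I_k$ against $\tau^{-d/2}dx$,
multiply by the indicator of $\ball_{a+6}$ in each variable of $I_k\setminus I_{k+1}$,
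and apply \eqref{eq:FP}. It follows that
\begin{align*}
 \int h_k=\tau^{-\frac d2|I_{k+1}\setminus I_k|}\,|\ball_{a+6}|^{|I_k\setminus I_{k+1}|}\int h_{k+1},
\end{align*}
and the number $h_0$ is at most $R^{Cn}$.
By Markov's inequality and a union bound, with high probability
the expression \eqref{eq:logM} is at most $Cn\log R+R^\eps$
whenever all the events $\Omega_k$ occur for some schedule of size $n$.

On $\calG$, they all occur for the following schedule.
For $1\leq k<m$, let $I_k$ consist of the particles with $|X_i(t_k)|\leq a+3$,
together with the particles of $I_{k-1}$ with $|X_i(t_k)|<a+5$.
Its size is at most $|I_{m-1}|$ plus the number of outward crossings of the shell $\{a+3\leq|x|\leq a+5\}$.
By \eqref{eq:modulus}, a crossing either lasts at least $R^{-3\eps}$ or has $\int|\phi_i|\,dt\geq1$.
Together with \eqref{eq:crude}, this gives
\begin{align*}
 n\leq CER^{-\eps_1}+\int_0^T\sum_{a<|X_i|<a+7}\big(R^{3\eps}+|\phi_i|^2\big)\,dt.
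\end{align*}
To conclude, apply \eqref{eq:mart} to the stochastic integral in \eqref{eq:logM},
and note that step $0$ contributes at most $\tau R^8\leq1$ to $\int|G-\tilde\phi|^2dt$.
\end{proof}

\section{The Energy Estimate, Proof of Proposition~\ref{prop:energy}}
\label{sect:energy}

Following \cite{fritz77,fritz87}, we localize the energy by a slowly varying weight.
We build this weight as an average of sharp cutoffs.
Fix a smooth nonincreasing $\psi$ that equals $1$ on $(-\infty,0]$ and $0$ on $[1,\infty)$,
and let $\psi_a(x):=\psi(|x|-a)$.
Given $\rho<\rho'$, let $(p_a)$ be the probability weights on the integers $a\in[\rho+1,\rho'-10]$
that are proportional to $\rho'-9-a$. Then $p_a\leq C/R$.
The function $\varphi:=\sum_ap_a\psi_a$ equals $1$ on $\ball_{\rho+1}$, vanishes outside $\ball_{\rho'-9}$, and satisfies
\begin{align}\label{eq:cutoff}
 |\nabla^2\varphi|\leq CR^{-1},\qquad
 \sup_{|y-x|\leq1}|\nabla\varphi(y)|^2\leq CR^{-2}\big(\varphi(x)+R^{-1}\big).
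\end{align}
With $\varphi_i:=\varphi(x_i)$, let $H_\varphi:=\frac12\sum_{i\neq j}\varphi_iU(x_{ij})\geq0$. Then
\begin{align}\label{eq:gradH}
 \nabla_iH_\varphi=-\varphi_i(F_i-\Xi_i)+R^{-1}\Xi_i,
\end{align}
where
\begin{align*}
 \Xi_i:=\frac1{2(\varphi_i+R^{-1})}
 \sum_{j\neq i}\Big(U(x_{ij})\nabla\varphi(x_i)+(\varphi_j-\varphi_i)\nabla U(x_{ij})\Big).
\end{align*}
From \eqref{eq:core}, \eqref{eq:pairs} and \eqref{eq:cutoff} we obtain
\begin{align}\label{eq:Xi}
 \sum_i(\varphi_i+R^{-1})|\Xi_i|^2\leq CR^{-2}S_{2s}(\rho'),
 \qquad
 |\dv\Xi|+|\Delta H_\varphi|\leq CS_{s+2}(\rho').
\end{align}

We first bound the dissipation. Here we can afford to estimate the It\^o term crudely, since $D$ is much larger than $E$.

\begin{lemma}\label{lem:diss}
With high probability,
\begin{align*}
 \calD(\tfrac32R)\leq D,\qquad
 \int_0^TS_{s+2}(\tfrac32R)\,dt\leq D,\qquad
 \int_0^TS_{2s}(\tfrac32R)\,dt\leq CEe_0\log R.
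\end{align*}
\end{lemma}

\begin{proof}
Apply It\^o's formula to $H_\varphi$ on $[0,T]$, and use \eqref{eq:mart} with $\Theta=\frac18\nabla H_\varphi$.
By \eqref{eq:gradH}, \eqref{eq:Xi}, \eqref{eq:crude} and Young's inequality,
the term $-\sum_i\varphi_i|F_i|^2$ absorbs the cross terms, and with high probability
\begin{align*}
 \calD(\rho)\leq CE+CR^{-1}\calD(\rho')+C\int_0^T\big(S_{s+2}(\rho')+R^{-2}S_{2s}(\rho')\big)\,dt.
\end{align*}
Separating the particles with $r_i^{-s}\leq e_0$ from the others gives
\begin{align}\label{eq:interp}
 S_{s+2}\leq e_0^{2/s}\big(W+S_{2s}/e_0\big).
\end{align}
Now apply Proposition~\ref{prop:square} to the radii $\rho'$ and $2\rho'-\rho$, and use \eqref{eq:small}. We get
\begin{align*}
 \calD(\rho)\leq R^{-\eps}\big(D+\calD(2\rho'-\rho)\big).
\end{align*}
Iterate this $\lceil6/\eps\rceil$ times, with equally spaced radii from $\frac74R$ to $2R$.
Since $\calD(2R)\leq CR^8$, we find $\calD(\frac74R)\leq D$.
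The other two bounds follow from Proposition~\ref{prop:square}, \eqref{eq:interp} and \eqref{eq:small}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:energy}]
Take $\rho=R$ and $\rho'=\frac32R$, and let $G^a_i:=\psi_a(x_i)(F_i-\Xi_i)$.
By \eqref{eq:gradH} and It\^o's formula,
\begin{align*}
 H_\varphi(\bfX(t_m))-H_\varphi(\bfX(t_1))
 =-\sum_ap_a\int_{t_1}^{t_m}G^a\circ d\bfX+R^{-1}\int_{t_1}^{t_m}\Xi\circ d\bfX.
\end{align*}
Apply Lemma~\ref{lem:second} to each $G^a$.
For $|x_i|\leq a$ we have $G^a_i-\phi_i=-\Xi_i-K_i$.
For a given particle, the radii $a\geq|x_i|$ have total weight at most $\varphi_i$,
and the radii with $a<|x_i|<a+7$ have total weight at most $C/R$.
The last integral is estimated directly, by \eqref{eq:mart} and $2\,\Xi_i\cdot\phi_i\leq|\Xi_i|^2+|\phi_i|^2$.
Using \eqref{eq:Xi} and \eqref{eq:crude}, we conclude that with high probability, for all $m\geq1$,
\begin{align*}
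 H_\varphi(\bfX(t_m))-H_\varphi(\bfX(t_1))
 \leq C\log R\,\Big[&ER^{-\eps_1}+R^{-2}\int_0^TS_{2s}(\rho')\,dt\\
 &+R^{-1}\Big(R^{3\eps}E+\calD(\rho')+\int_0^TS_{s+2}(\rho')\,dt\Big)\Big].
\end{align*}
By Lemma~\ref{lem:diss} and \eqref{eq:small}, the right side is $o(E)$.

On $\calG$, the particles of $\ball_{2R}$ move by at most $R^{-3}$ in one step,
and their distances are at least $1/R$.
With \eqref{eq:pairs}, this gives $H_\varphi(\bfX(t_1))\leq CW(\bfX(0);\ball_{2R})=o(E)$.
In the same way, since $u(r)\geq cr^{-s}$ for $r\leq r_0$, we have for $t\in[t_{m-1},t_m]$
\begin{align*}
 W(\bfX(t);\ball_R)\leq CW(\bfX(t_m);\ball_{R+1})\leq CH_\varphi(\bfX(t_m))+CER^{-\eps_1}=o(E).
\end{align*}
Thus $\calG_R(0)$ holds with high probability.
The exceptional probability $R^Ce^{-cR^\eps}$ is at most $\exp(-R^{\eps/2})$ for large $R$.
\end{proof}

\section{Comparison, Proof of Proposition~\ref{prop:compare}}
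\label{sect:compare}

Here $\bfx$ is again the initial condition.
By Proposition~\ref{prop:reg}, we can take $A$ to be a power of $\log n$
such that $\calR_A$ has probability at least $1-n^{-3}$ for both $\bfX$ and $\bfX^n$.
Let $L$ denote a power of $\log n$ that may change from line to line.

Suppose that $\bfY$ is indexed by the particles with $|x_j|\leq n$,
and that at a given time both $\bfX$ and $\bfY$ satisfy \eqref{eq:reg} with the constant $2A$.
Set $\delta_j:=|X_j-Y_j|$ if $|x_j|\leq n$, and $\delta_j:=1$ otherwise.
The particles with $|x_j|\leq2n$ are displaced by at most $L$ and have $r_j\geq1/L$.
The others are displaced by at most $|x_j|/8$. Hence $\delta_j\leq L$ for all $j$, and
\begin{align}\label{eq:lip}
 |\phi_i(\bfX)-\phi_i(\bfY)|\leq L\sum_j(1+|x_{ij}|)^{-5}(\delta_i+\delta_j),\qquad|x_i|\leq n.
\end{align}
For an exponential tail, $(1+|x_{ij}|)^{-5}$ can be replaced by $e^{-2|x_{ij}|/L_1}$,
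where $L_1$ is a fixed power of $\log n$.

\subsection{Proof of Part (a)}
With a polynomial tail, a direct Gronwall argument fails,
since the amplification $e^{LT}$ exceeds every power of $n$.
We instead absorb the discrepancy in the noise,
in the spirit of the generalized couplings of \cite{kulik20}.

Let $\varrho(t):=n/2-nt/(4T)$, and call particle $i$ \emph{tied} at time $t$ if $|x_i|\leq\varrho(t)$.
Define $\bfY=(Y_i)_{|x_i|\leq n}$, with $Y_i(0)=x_i$, as follows.
While $i$ is tied, $Y_i=X_i$. Otherwise $dY_i=\phi_i(\bfY)\,dt+\sqrt2\,dB_i$.
Let $\sigma$ be the infimum of the times at which \eqref{eq:reg}, with the constant $2A$, fails for $\bfX$ or $\bfY$.
At time $\sigma$ we untie all the particles.
Then $\bfY$ solves the finite system with the noise $\bfB+\bfh$, where
$\sqrt2\,\dot h_i=\phi_i(\bfX)-\phi_i(\bfY)$ while $i$ is tied, and $\dot h_i=0$ otherwise.

We claim that, up to time $\sigma\wedge T$,
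\begin{align*}
 \delta_i(t)<\omega_i(t):=n^{-13/8}\big(1+(|x_i|-\varrho(t))_+\big)^{7/4}\quad\text{for all }i.
\end{align*}
This is clear at $t=0$, for tied particles, and for $|x_i|>n$.
We have $\omega_j\leq\omega_i(1+|x_{ij}|)^{7/4}$ and $5-\frac74>d$.
So, as long as $\delta_j\leq\omega_j$ for all $j$, \eqref{eq:lip} gives
\begin{align}\label{eq:barrier}
 |\phi_i(\bfX)-\phi_i(\bfY)|\leq L\omega_i.
\end{align}
Consider an untied particle. If $|x_i|-\varrho(t)\geq n^{27/28}$, then $\omega_i\geq n^{1/16}>\delta_i$.
Otherwise $\dot\omega_i\geq cn^{1/28}\omega_i$, which by \eqref{eq:barrier} exceeds the rate of change of $\delta_i$.
So there is no first time at which $\delta_i=\omega_i$, and the claim follows.

At most $Ln^3$ particles are tied, and for them $\omega_i=n^{-13/8}$. By \eqref{eq:barrier},
\begin{align*}
 \int_0^T|\dot\bfh|^2dt\leq Ln^{3-13/4}\leq n^{-1/5}.
\end{align*}
By Girsanov's theorem, Pinsker's inequality and Lemma~\ref{lem:finite},
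the laws of $\bfY$ and $\bfX^n$ are within $n^{-1/10}$ in total variation.
If $\sigma<T$, then $\calR_A$ fails for $\bfX$ or for $\bfY$. Hence $\bbP(\sigma<T)\leq2n^{-3}+n^{-1/10}$.
If $\sigma\geq T$, then $Y_i=X_i$ on $[0,T]$ whenever $|x_i|\leq n/4$.
These three facts prove Part (a). \qed

\subsection{Proof of Part (b)}
Take $\bfY=\bfX^n$, on the event that $\calR_A$ holds for both processes, and let
\begin{align*}
 \Lambda(t):=1+\max_{|x_i|\leq n}\delta_i(t)\,e^{(n-|x_i|)/L_1}.
\end{align*}
Then $\delta_j\leq\Lambda\,e^{-(n-|x_i|)/L_1}e^{|x_{ij}|/L_1}$ for all $i$ and $j$.
The noise cancels in $X_i-Y_i$, so the exponential form of \eqref{eq:lip} gives
$\Lambda(t)\leq1+L\int_0^t\Lambda\,dt'$, and hence $\Lambda\leq e^{LT}$.
For $|x_i|\leq n/2$ it follows that $\delta_i\leq\exp(LT-n/(2L_1))\leq e^{-\sqrt n}$. \qed

\begin{thebibliography}{99}

\bibitem{agmon67}
S.~Agmon and L.~Nirenberg.
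Lower bounds and uniqueness theorems for solutions of differential equations in a Hilbert space.
\emph{Comm. Pure Appl. Math.}, 20:207--229, 1967.

\bibitem{akr98}
S.~Albeverio, Yu.~G. Kondratiev, and M.~R\"ockner.
Analysis and geometry on configuration spaces: the Gibbsian case.
\emph{J. Funct. Anal.}, 157:242--291, 1998.

\bibitem{assiotis26}
T.~Assiotis and F.~Li.
Infinite-dimensional Dyson Brownian motion(s).
\emph{arXiv:2609.26386}, 2026.

\bibitem{aha98}
F.~Aurenhammer, F.~Hoffmann, and B.~Aronov.
Minkowski-type theorems and least-squares clustering.
\emph{Algorithmica}, 20:61--76, 1998.

\bibitem{cmp00}
E.~Caglioti, C.~Marchioro, and M.~Pulvirenti.
Non-equilibrium dynamics of three-dimensional infinite particle systems.
\emph{Comm. Math. Phys.}, 215:25--43, 2000.

\bibitem{fritz87}
J.~Fritz.
Gradient dynamics of infinite point systems.
\emph{Ann. Probab.}, 15:478--514, 1987.

\bibitem{fritz77}
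J.~Fritz and R.~L. Dobrushin.
Non-equilibrium dynamics of two-dimensional infinite particle systems with a singular interaction.
\emph{Comm. Math. Phys.}, 57:67--81, 1977.

\bibitem{horowitz14}
J.~M. Horowitz and M.~Esposito.
Thermodynamics with continuous information flow.
\emph{Phys. Rev. X}, 4:031015, 2014.

\bibitem{jin17}
C.~Jin, R.~Ge, P.~Netrapalli, S.~M. Kakade, and M.~I. Jordan.
How to escape saddle points efficiently.
In \emph{Proceedings of the 34th International Conference on Machine Learning}, pages 1724--1732, 2017.

\bibitem{katori10}
M.~Katori and H.~Tanemura.
Non-equilibrium dynamics of Dyson's model with an infinite number of particles.
\emph{Comm. Math. Phys.}, 293:469--497, 2010.

\bibitem{kulik20}
A.~Kulik and M.~Scheutzow.
Well-posedness, stability and sensitivities for stochastic delay equations: a generalized coupling approach.
\emph{Ann. Probab.}, 48:3041--3076, 2020.

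\bibitem{lang77}
R.~Lang.
Unendlich-dimensionale Wienerprozesse mit Wechselwirkung. I, II.
\emph{Z. Wahrsch. Verw. Gebiete}, 38:55--72 and 39:277--299, 1977.

\bibitem{osada96}
H.~Osada.
Dirichlet form approach to infinite-dimensional Wiener processes with singular interactions.
\emph{Comm. Math. Phys.}, 176:117--131, 1996.

\bibitem{osada20}
H.~Osada and H.~Tanemura.
Infinite-dimensional stochastic differential equations and tail $\sigma$-fields.
\emph{Probab. Theory Related Fields}, 177:1137--1242, 2020.

\bibitem{seifert05}
U.~Seifert.
Entropy production along a stochastic trajectory and an integral fluctuation theorem.
\emph{Phys. Rev. Lett.}, 95:040602, 2005.

\bibitem{serre18}
D.~Serre.
Divergence-free positive symmetric tensors and fluid dynamics.
\emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire}, 35:1209--1234, 2018.

\bibitem{serre21}
D.~Serre.
Hard spheres dynamics: weak vs strong collisions.
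\emph{Arch. Ration. Mech. Anal.}, 240:243--264, 2021.

\bibitem{tsai16}
L.-C. Tsai.
Infinite dimensional stochastic differential equations for Dyson's model.
\emph{Probab. Theory Related Fields}, 166:801--850, 2016.

\bibitem{yoshida96}
M.~W. Yoshida.
Construction of infinite-dimensional interacting diffusion processes through Dirichlet forms.
\emph{Probab. Theory Related Fields}, 106:265--297, 1996.

\end{thebibliography}

\end{document}
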